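# Microlocal perverse sheaves in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gelfand, MacPherson and Vilonen embedded the stack of microlocal perverse sheaves in an elementary stack of melded Morse systems, and left open the problem of finding the image. We solve this problem for an arbitrary Lagrangian support. Near any point, the image is cut out by explicit polynomial relations among the linear maps that make up a melded Morse system. There are two relations for each apparent double point of a curve section of the support. As an application, we show that for a normal support the embedding is an equivalence if and only if the support is nonsingular in codimension two.

## 0. Introduction

This paper is concerned with describing microlocal perverse sheaves by linear algebra. Let $X$ be a complex manifold, $\Lambda\subset T^*X$ a conic Lagrangian variety, and $\mathrm E_\Lambda$ the stack of microlocal perverse sheaves supported on $\Lambda$. Write $\Lambda=\Lambda^0\cup\Lambda^1\cup\Lambda^2$, where $\Lambda^0$ is the generic part, $\Lambda^1$ is the union of the strata of codimension one, and $\Lambda^2$ is the rest.

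Gelfand, MacPherson and Vilonen [GMV2] constructed a stack $\mathrm M_\Lambda$ of *melded Morse systems*. Such a system consists of a local system of Morse groups on $\Lambda^0$, together with Picard–Lefschetz maps between the Morse groups that come together along $\Lambda^1$. They proved that the natural functor $\nu:\mathrm E_\Lambda\to\mathrm M_\Lambda$ is fully faithful, and is an equivalence away from $\Lambda^2$. They left open the conditions that $\Lambda^2$ imposes.

Kashiwara and Vilonen [KV] later proved that, with complex coefficients, nothing new is imposed in codimension three or more. Their theorem does not say what the conditions in codimension two are. These have been found for particular varieties, for instance in [BG], but to our knowledge not in general. Here we determine them for every $\Lambda$.

To explain the answer, fix $\xi\in\Lambda^2$ and put $\Lambda$ in generic position. It is then the conormal variety to the graph of a multivalued function $t_1(x),\dots,t_n(x)$. Restrict $x$ to a general complex line passing close to the image of $\xi$; we call this line a *probe*.

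If a melded Morse system $F$ comes from a perverse sheaf, then along the probe there are maps $m_{ij}(x)$ from the $i$-th Morse group to the $j$-th. Near a zero of $t_j-t_i$ these maps are prescribed by $F$. They can be continued from there along the curves on which $\arg(t_j-t_i)$ is constant, using the Picard–Lefschetz formula.

A critical point $c$ of $t_j-t_i$ with nonzero critical value, which we call a *chord*, is reached in this way from two sides. We therefore obtain two values of $m_{ij}$ at $c$. Their difference $\partial_cF$ is a noncommutative polynomial, with integer coefficients, in the maps that make up $F$. There are $2\delta$ chords, where $\delta$ is the number of nodes that the curve $(x,t_i,t_i')$ acquires when the coordinate $t$ is forgotten.

**Theorem A** (Theorems 5.1 and 5.4). *Over any field of coefficients, a melded Morse system $F$ is a microlocal perverse sheaf near $\xi$ if and only if $\partial_cF=0$ for the $2\delta$ chords of one probe at $\xi$. Over $\mathbb C$, the system $F$ lies in the image of $\nu$ if and only if these relations hold at one point, chosen at will, on each irreducible component of $\Lambda^2$ of codimension two.*

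For every $\delta$ there is a variety for which none of the $2\delta$ relations can be omitted (§6). The integrality of the relations also lets us pass between characteristics, and this leads to our second result.

**Theorem B** (Theorem 7.1). *Let $\Lambda$ be normal and take complex coefficients. Then $\nu$ is an equivalence of stacks if and only if $\Lambda$ is nonsingular in codimension two.*

For non-normal $\Lambda$ we do not have a geometric criterion for the relations to be vacuous.

The method draws on several sources. The description of perverse sheaves on a line by maps between vanishing cycles is due to [GMV1]. Its rectilinear form, and the deformation argument for it in §3, are due to Kapranov, Soibelman and Soukhanov [KSS]. The continuation rule is the wall-crossing formula of Cecotti and Vafa [CV], organized as in spectral networks [GMN] and attractor flows [KoS]; see [Ku] for a sheaf-theoretic use of such networks. The expression $\partial_cF$ is analogous to the differential of a Reeb chord, computed by flow trees [Ek].

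## 1. Legendrian varieties, fronts and probes

This section sets up the geometry. We projectivize, so $\Lambda$ is now a Legendrian variety of dimension $d$ in an open subset of $P^*X$. The zero section is treated in Remark 2.2. Fix a closed analytic subset $Z\subset\Lambda$ of codimension at least two, and a point $\xi\in Z$.

After a contact transformation, $\Lambda\to X$ is finite at $\xi$ [KK, Corollary 1.6.4]. Choose coordinates $(x,t)\in\mathbb C^d\times\mathbb C$ on $X$ such that $\xi$ is $dt$ at the origin. Near $\xi$ we then have coordinates $(x,t,y)$ and the contact form $dt-y\,dx$. This form vanishes on every analytic subset of $\Lambda$. Hence $t$ is locally constant on $\Lambda\cap\{x=0\}$, and $\rho(x,t,y)=x$ is also finite at $\xi$.

Shrink $\Lambda$ so that $\rho:\Lambda\to B$ is finite over a neighborhood $B$ of $0$, with $\rho^{-1}(0)=\{\xi\}$. Then $\Lambda$ is the conormal variety of its image $H\subset B\times\mathbb C$, the *front*. We write $H_x\subset\mathbb C$ for the fibre of the front over $x$.

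Choose a hypersurface $\Delta\subset B$ containing $\rho(Z)$, outside of which $H\to B$ is a covering. Choose a closed analytic subset $Y\subset\Delta$ of codimension at least two in $B$, containing $\rho(Z)$ and the singular locus of $\Delta$, such that $\#H_x$ is locally constant on $\Delta-Y$.

A *pair* is a point $w=(p,q)$ of $\Lambda\times_B\Lambda$. We set
$$f(w)=t(q)-t(p),$$
and call $|f(w)|$ the *length* of $w$.

Take linear coordinates $x=(x_1,s)$ such that $\{s=0\}$ meets $\Delta$ only at $0$. Shrink $B$ to a product $D'\times S$ of a disk and a ball, so that $\Delta$ lies over the interior of a smaller closed disk $D\subset D'$ centered at $0$. We call such a $B$ a *box* at $\xi$.

**Definition 1.1.** A *probe* is a disk $\ell=D\times\{s\}$ with the following properties.

(a) It misses $Y$ and is transverse to $\Delta$.

(b) Distinct points of $\Lambda$ over the same point of $\ell\cap\Delta$ have distinct values of $y_1$.

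(c) On the curve of pairs of nonzero length over $\ell-\Delta$, the critical points of $f$ are nondegenerate.

(d) On the pairs of nonzero length over $\partial\ell$, the outward radial derivative of $|f|$ is positive.

The critical points in (c) are the *chords* of $\ell$.

Since $\partial f/\partial x_1=y_1(q)-y_1(p)$, a chord is an ordered pair of distinct points of the curve $\rho^{-1}(\ell)$ with the same image in the $(x_1,y_1)$-plane. So there are $2\delta$ chords, where $\delta$ is the number of apparent double points of this curve.

**Lemma 1.2.** *For general linear coordinates, a small box and general $s$, the disk $D\times\{s\}$ is a probe.*

*Proof.* Property (a) holds for general $s$ because $\Delta\to S$ is finite.

On the set of pairs with $y(p)=y(q)$, the form $df=(y(q)-y(p))\,dx$ vanishes. Near $(\xi,\xi)$ this set therefore lies in $\{f=0\}$, and so it is the diagonal. Thus the functions $\langle y(q)-y(p),v\rangle$, for $v\in\mathbb C^d$, have no common zero off the diagonal.

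Take a general $v$ as the $x_1$-direction. By Bertini's theorem, the zero set of $y_1(q)-y_1(p)$ off the diagonal is smooth and reduced over $B-\Delta$, and its part over $\Delta$ has dimension at most $d-2$. Since $\dim S=d-1$, a general $s$ satisfies (b), and also (c) by Sard's theorem.

Finally, for $s=0$ the off-diagonal branches of $f$ are nonzero Puiseux series in $x_1$ vanishing at $0$. So (d) holds for $s=0$ if $D$ is small, and it persists for small $s$. ∎

**Lemma 1.3.** *If $\ell$ satisfies* (a), *then $\ell$ meets every irreducible component of $\Delta$, and $\pi_1(\ell-\Delta)\to\pi_1(B-\Delta)$ is onto.*

*Proof.* This is Zariski's argument. Each component of $\Delta$ is finite over $S$ and so maps onto $S$. Away from the branch locus of $\Delta\to S$, the space $B-\Delta$ is a fibre bundle, and every loop can be moved into this bundle. The bundle has a section $x_1=\mathrm{const}\in\partial D$. Its fundamental group is generated by loops in a fibre and loops in the section. The latter are trivial in $B-\Delta$, because the section extends over the ball $S$. ∎

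## 2. Microlocal perverse sheaves

In this section we collect what we need about the stack $\mathrm E$, with coefficients in a field $k$. We regard $\mathrm E_\Lambda$ as a stack on $\Lambda$, and write $\mu$ for microlocalization. For the first three facts below see [W], [KS, 6.1.2, 10.3.20] and [GMV2, §§2, 6]. The fourth is [KV, Theorem 1.1].

**(E1)** $\mathrm E$ is a stack of abelian categories, locally invariant under contact transformations, whose objects have Legendrian support. Morphisms $A\to A'$ are the sections of $H^0\mu hom(A,A')$ on the corresponding conic set. The complex $\mu hom(A,A')[\dim X]$ is perverse.

**(E2)** Morphisms extend uniquely across closed analytic sets of dimension at most $d-2$.

**(E3)** Suppose $\Lambda\to X$ is finite at $p$. Then each object of the stalk $(\mathrm E_\Lambda)_p$ is $\mu P$ for a germ of a perverse sheaf $P$ whose projectivized characteristic variety lies in the germ of $\Lambda$ at $p$.

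**(E4)** If $k=\mathbb C$, objects of $\mathrm E_\Lambda$ extend uniquely across closed analytic subsets of codimension at least three in $\Lambda$.

Theorem 5.1 of [GMV2] identifies melded Morse systems on $U$ with objects of $\mathrm E_\Lambda(U-\Lambda^2)$, and it identifies $\nu$ with restriction. Accordingly, for any $k$ and $Z$ we put
$$\mathrm M_\Lambda(U)=\mathrm E_\Lambda(U-Z).$$
Our problem is to decide which objects extend across $Z$.

Fix a box $B$, and let $\pi:B\times\mathbb C\to B$ be the projection. Let $P$ be a perverse sheaf whose projectivized characteristic variety lies in $\Lambda$. The fibres of $\pi$ are noncharacteristic for $P$, so $P[-d]$ is perverse on each fibre. Also $R\pi_*P$ is locally constant and commutes with restriction to fibres. The same holds on $V\times K$, where $K$ is a closed disk and $V\times\partial K$ misses the front.

An *acyclic family* over an open set $V\subset B$ is a sheaf $G$ on $V\times\mathbb C$ such that $G[d+1]$ is a perverse sheaf of this kind and $R\pi_*G=0$. We abbreviate $\mu(G[d+1])$ to $\mu G$. The condition $R\pi_*G=0$ is the device of [GMV1] for working modulo local systems.

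**Lemma 2.1.** *Let $a\in H_x$. Consider the germs at $x$ of acyclic families whose singularities lie in the germ of $H$ at $(x,a)$. The functor $\mu$ is an equivalence from their category to $\prod_p(\mathrm E_\Lambda)_p$, where $p$ runs over the points of $\Lambda$ above $(x,a)$.*

*Proof.* Let $G,G'$ be two such germs. The stalk of $G'$ at $(x,a)$ equals its cohomology on the fibre over $x$, so it is zero. Sato's triangle
$$D'G\otimes G'\to R\mathcal Hom(G,G')\to R\dot\pi_{X*}\,\mu hom(G,G')$$
(see [KS, §4.4]) and (E1) now show that $\mu$ is fully faithful.

For essential surjectivity it is enough to treat one $p$ and take direct sums. Let $P$ be given by (E3) on $V\times K$, and let $P'$ be the cone of $\pi^{-1}R\pi_*P\to P$. Then $\mu P'=\mu P$ and $R\pi_*P'=0$.

The perverse cohomology of $P'$ in nonzero degrees is locally constant. The stalk of $P'$ at $(x,e)$, for $e\in\partial K$, is $R\Gamma(\{x\}\times K,e;P)[1]$, a space of vanishing cycles placed in degree $-d-1$. Hence $P'$ is perverse. An acyclic perverse sheaf on a disk has no cohomology sheaf in degree $0$, so $P'=G[d+1]$ for a sheaf $G$. Extend $G$ to $V\times\mathbb C$ as a local system outside $V\times K$. ∎

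Let $F\in\mathrm M_\Lambda(\Lambda)$ and $p\notin Z$. The lemma associates to the germ of $F$ at $p$ an acyclic family $G_p$, the *local model* of $F$ at $p$. Its restriction to the fibre over $\rho(p)$ is a local system $\Phi_p$ on the circle of directions at $t(p)$.

For generic $p$, the space $\Phi_p$ is the Morse group. In codimension one, the nearby fibres of $G_p$ are the perverse sheaves on a disk from which $F$ is assembled in [GMV2, §§4–5]. For $x\notin\rho(Z)$ and $a\in H_x$ we put $G_a=\bigoplus G_p$ and $\Phi_a=\bigoplus\Phi_p$, with sums over the points above $(x,a)$.

**Remark 2.2.** A conic Lagrangian $\Lambda\subset T^*X$, zero section included, is isomorphic to the Legendrian $\Lambda\times\{(0;dt)\}$ in $P^*(X\times\mathbb C)$. An object $F$ extends if and only if $F\boxtimes k_0$ does.

Indeed, by [KS, 6.6.1] an extension of $F\boxtimes k_0$ is, at a given covector, of the form $A\boxtimes k_0$. The Morse groups of $A$ are those of $F$, so $A$ is microlocally perverse. It extends $F$ because $\mu hom$ is conic and compatible with closed embeddings. Thus our results apply on all of $T^*X$.

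## 3. Families of perverse sheaves on a line

In this section we describe, locally on $B$, all acyclic families with a given microlocalization.

### Transports

Let $G$ be a fibre of an acyclic family. It is an acyclic constructible sheaf on $\mathbb C$ with no sections of finite support. Let $K$ be a closed disk whose boundary avoids the singular points. On $\partial K$ put
$$\Phi_K=G/\Gamma(K,G).$$
Let $u_K:G\to\Phi_K$ be the projection. Define $v_K:\Phi_K\to G$ by $T_K=1-v_Ku_K$, where $T_K$ is the counterclockwise monodromy along $\partial K$.

Suppose disjoint disks $K_i$ contain all the singular points, and are joined to a point $e$ by arcs meeting only at $e$. By Mayer–Vietoris, acyclicity of $G$ is equivalent to the conditions
$$H^1(K_i,G)=0\ \text{ for all } i,\qquad (u_{K_i}):G_e\xrightarrow{\ \sim\ }\bigoplus\Phi_{K_i}.\tag{3.1}$$
We have $H^1(K,G)=0$ for every $K$, since $H^2(\mathbb C,K;G)=0$. So the quotient $G^K$ of $G|_K$ by the constant sheaf $\Gamma(K,G)$ is again acyclic. This construction works in families and does not change the microlocalization over $K$.

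For a path $\gamma$ from $\partial K$ to $\partial K'$ avoiding the singular points, the *transport* along $\gamma$ is
$$m_\gamma=u_{K'}\,\gamma_*\,v_K .$$

Suppose two paths both reach a disk $K''$ along $\gamma'$ and leave it along $\gamma''$. Suppose that $\gamma^-$ goes around $K''$ clockwise and $\gamma^+$ counterclockwise. The identity $T=1-vu$ gives the Picard–Lefschetz formula
$$m_{\gamma^-}=m_{\gamma^+}+m_{\gamma''}\,h\,m_{\gamma'},\tag{3.2}$$
where $h$ is clockwise parallel translation in $\Phi_{K''}$.

**Lemma 3.1.** *Let $K_i\subset K$ be a small disk around a singular point, and let $\gamma$ be a simple path in $K$ from $\partial K_i$ to $\partial K$. Let $\gamma_1,\gamma_2$ be paths in $K$ with the same endpoints on $\partial K$. Then*
$$\gamma_*v_{K_i}=v_K\,\alpha,\qquad u_{K_i}\gamma_*^{-1}=\beta\,u_K,\qquad \gamma_{1*}-\gamma_{2*}=v_K\,\Pi\,u_K,$$
*where $\alpha,\beta,\Pi$ depend only on $G^K$ and the paths, compatibly with direct sums. Transports along paths inside $K$ are the same for $G$ and for $G^K$.*

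*Proof.* The last statement holds because $G\to G^K$ induces isomorphisms on the spaces $\Phi$.

Complete $\gamma$ to a system of arcs joining its endpoint to all the singular points in $K$. Number them so that $T_K=T_n\cdots T_1$, where $T_j=1-v_ju_j$. Each $u_j$ factors through $u_K$, which gives $\beta$.

By (3.1) for $G^K$, the map $(u_j):\Phi_K\to\bigoplus\Phi_{K_j}$ is bijective. So is $U=(u_jT_{j-1}\cdots T_1)_j$, which differs from it by a unitriangular matrix. Telescoping $1-T_K$ gives $v_K=\sum v_jU_j$. We may therefore take for $\alpha$ the restriction of $U^{-1}$ to $\Phi_{K_i}$.

Thus each $T_j$ has the form $1-v_K\Pi u_K$. So does $T_j^{-1}=1+v_j(1-u_jv_j)^{-1}u_j$, and so does any product of these operators. In each case $\Pi$ is computed from $G^K$. This gives the third identity. ∎

### Gluing

**Lemma 3.2.** *Let $V$ be a ball, and let $K_a$ be disjoint disks, joined to a base point as in* (3.1). *Let $G_a$ be acyclic families over $V$ with singularities in the interior of $V\times K_a$. Consider acyclic families $G$ with singularities in these sets, equipped with isomorphisms $G^{K_a}\cong G_a$. They have no nontrivial automorphisms. The transports through the base point identify their isomorphism classes with $\prod_{a\ne b}\operatorname{Hom}(\Phi_{K_a},\Phi_{K_b})$.*

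*Proof.* On $V\times K_a$, the sheaf $G$ is an extension of $G_a$ by a constant sheaf $C$. Since $R\pi_*G_a=0$, Verdier duality gives $R\pi_!R\mathcal Hom(G_a,C)=0$ on the open disk. Hence the restriction map
$$\operatorname{Ext}^i_{V\times K_a}(G_a,C)\to\operatorname{Ext}^i_{V\times\partial K_a}(G_a,C)$$
is bijective for all $i$.

To give $G$ is therefore to give a local system outside the disks, with surjections $u_a$ onto the $G_a|_{V\times\partial K_a}$. These must have constant kernels and must identify $G_e$ with $\bigoplus\Phi_{K_a}$.

The complement of the disks has a free fundamental group. So these data amount to maps $v_a:\Phi_{K_a}\to\bigoplus_b\Phi_{K_b}$ such that $1-u_av_a$ is the given monodromy of $G_a$. The operator $1-v_au_a$ is then automatically invertible, and the components $u_bv_a$ with $b\neq a$ are arbitrary. ∎

### The sheaf of lifts

Fix a melded Morse system $F$ over the box $B$. A *lift* of $F$ over $V\subset B-\rho(Z)$ is an acyclic family $G$ together with an isomorphism $\mu G\cong F|_{\rho^{-1}V}$.

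By Lemma 2.1, a germ of a lift at $x$ is exactly a gluing of the local models $G_a$, $a\in H_x$, as in Lemma 3.2. In particular lifts have no nontrivial automorphisms. Since perverse sheaves form a stack, the isomorphism classes of lifts form a sheaf of sets $\mathcal L$ on $B-\rho(Z)$.

Let $w=(p,q)$ be a pair of nonzero length over $x$. Take the segment from $t(p)$ to $t(q)$, indented so as to leave on its left every point of $H_x$ that lies in between. The $(p,q)$-component of the transport along this path is a map
$$m_w(G):\Phi_p\to\Phi_q .$$
Both local systems are evaluated on the segment. We write $\operatorname{Hom}(w)$ for the space of all such maps.

**Proposition 3.3.** *Let $x\notin\rho(Z)$.*

(1) *The maps $m_w$ give a bijection $\mathcal L_x\to\prod\operatorname{Hom}(w)$, the product being over the pairs of nonzero length over $x$.*

(2) *There is a ball $V$ around $x$ to which all elements of $\mathcal L_x$ extend. For $x'\in V$ the resulting map $\mathcal L_x\to\mathcal L_{x'}$ is injective, and it is bijective if $\#H_{x'}=\#H_x$.*

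*Proof.* (2) Take $V$ so small that Lemma 3.2 applies to the local models. The transports of that lemma can be read off on any fibre, which gives injectivity. If $\#H_{x'}=\#H_x$, each $K_a$ contains exactly one point of $H_{x'}$. The $G_a$ are then also the local models at $x'$, which gives bijectivity.

(1) The proof of Lemma 3.2 describes $\mathcal L_x$ in terms of local systems outside small disks. This description can be carried along any motion of the disks.

Under a small motion, (3.2) shows that each segment transport changes by a sum of products of transports along proper subsegments. Such a substitution is unitriangular with respect to length, hence bijective. So the truth of (1) is locally constant on the connected space of configurations.

For points on a circle, the segments are homotopic to paths through the center, and (1) is Lemma 3.2. ∎

Take the disks $K_a$ centered at the points of $H_x$, with a common radius so small that a segment from $K_a$ to $K_b$ meets only disks centered on $[a,b]$. Over a small $V$, the variety $\Lambda$ breaks into pieces indexed by $\rho^{-1}(x)$. So each pair $w'$ over $V$ *specializes* to a pair $w$ over $x$.

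**Proposition 3.4.** *Let $G\in\mathcal L_x$. Let $w'$ be a pair of nonzero length over $x'\in V-\Delta$, specializing to $w=(p,q)$.*

(1) *Suppose $w$ has length zero. Then $m_{w'}(G)=m_{w'}(G_p)$ if $p=q$, and $m_{w'}(G)=0$ if $p\ne q$.*

(2) *Suppose $w$ has nonzero length. Then*
$$m_{w'}(G)=\lambda_{w'}(m_w(G))+R_{w'},$$
*where $\lambda_{w'}$ is linear and $R_{w'}$ is a polynomial in the transports of $G$ along proper subsegments of $w$. Neither $\lambda_{w'}$ nor this polynomial depends on $G$. For fixed $x'$ and $w$, the map $(\lambda_{w'}):\operatorname{Hom}(w)\to\bigoplus_{w'}\operatorname{Hom}(w')$ is bijective.*

(3) *If $x\notin\Delta$, the formula in* (2) *reads*
$$m_{w'}=\sum m_{(p_{n-1},p_n)}\,h\cdots h\,m_{(p_1,p_2)}\,h\,m_{(p_0,p_1)}.\tag{3.3}$$
*The sum is over chains $p=p_0,\dots,p_n=q$, $n\geq1$, lying in this order on the segment $w$, whose intermediate members have moved at $x'$ strictly to the right of the segment $w'$. Morse groups over $x$ and $x'$ are identified by parallel translation.*

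*Proof.* In case (1) the segment lies in a single disk $K_a$, so the transport can be computed in $G_a=\bigoplus G_p$.

In case (2), cut the segment $w'$ where it crosses the circles $\partial K_a$, and apply Lemma 3.1. The first and last pieces contribute maps $\alpha$ into $\Phi_p$ and $\beta$ out of $\Phi_q$. Each passage through an intermediate disk equals the counterclockwise detour around it, plus a term $v\Pi u$. Expanding, we get $\beta m_w\alpha$ plus terms that each contain transports along at least two different proper subsegments. Formula (3.3) is the same expansion, carried out with (3.2).

Let $\eta$ be in the kernel of $(\lambda_{w'})$. Compare the lift whose only nonzero coordinate is $m_w=\eta$ with the lift whose coordinates all vanish. The nonlinear terms vanish for both, so the two lifts have the same coordinates at $x'$. By Proposition 3.3, $\eta=0$. Finally, the source and target have the same dimension, by (3.1) applied to $G_p$ and $G_q$. ∎

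## 4. The relations on a melded Morse system

In this section we construct the maps $\partial_cF$. Fix a probe $\ell$, and let $W$ be the compact space of pairs over $\ell$.

Call a direction *exceptional* if it is $\arg f(w)$ for a chord $w$, or for a pair of nonzero length over $\ell\cap\Delta$. There are finitely many exceptional directions. We shall define $m_w\in\operatorname{Hom}(w)$ for every pair whose direction $\theta$ is not exceptional.

**Step 0. The arcs.** The set $\{w\in W: f(w)\in e^{i\theta}\mathbb R_{>0}\}$ is a one-dimensional manifold, on which length is a local coordinate. If we follow it in the direction of decreasing length, condition (d) keeps us inside $\ell$. So it is a finite union of arcs, each beginning at a pair of length zero over $\ell\cap\Delta$.

An *event* is a point of an arc at which some third point of the front lies on the segment, without doing so at all nearby points of the arc. By real analyticity the events are isolated. They form a bounded subanalytic set, so there are finitely many.

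**Step 1. Initial values.** Suppose an arc begins at $(p,q)$. Near its beginning we put
$$m_w=m_w(G_p)\ \text{ if } p=q,\qquad m_w=0\ \text{ if } p\ne q.$$
Between events we continue $m_w$ by parallel translation of the Morse groups.

**Step 2. Crossing an event.** Let $w$ be an event. Write (3.3) for a point $w'$ just before $w$ on the arc, and solve it for $m_w$. Then use (3.3) again to define $m_{w'}$ just after $w$.

The other terms of these equations involve only shorter pairs of the same direction $\theta$. So we can treat the finitely many events in order of length. When a single point $p_1$ crosses the segment, the rule is
$$m_{(p,q)}\longmapsto m_{(p,q)}\pm m_{(p_1,q)}\,h\,m_{(p,p_1)},$$
with the plus sign if $p_1$ crosses from left to right.

**Step 3. The two values at a chord.** Let $c$ be a chord over $x$. Choose a disk $V_c\subset\ell-\Delta$ around $x$ so small that:

- formula (3.3) applies on $V_c$;
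- the proper subsegments of $c$ stay shorter than $|f(c)|$ on $V_c$;
- on the sheet of $W$ through $c$, the set $\{|f|<|f(c)|\}$ consists of two sectors.

Choose points $x_+,x_-\in V_c$, one under each sector, over which no pair has an exceptional direction.

Write (3.3) for $c$ and all its subsegments, with $x'=x_\pm$. On the left put the values found in Steps 1 and 2. Regard the maps on the right as unknowns. The system is unitriangular, so it has a unique solution. Denote its entry at $c$ by $m_c^\pm$. If no third point lies on the segment $c$, this is simply the value at $x_\pm$.

**Definition 4.1.** The *defect* of $F$ at the chord $c=(p,q)$ is
$$\partial_cF=m_c^+-m_c^-:\ \Phi_p\to\Phi_q .$$

**Remark 4.2.** Unwinding the construction expresses $\partial_cF$ as a finite sum of composites, with integer coefficients. The factors are parallel translations of Morse groups and the initial maps of Step 1. The composites and their coefficients depend only on the geometry, and not on $F$ or $k$.

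## 5. Equivalence in all codimensions

In this section we prove that the relations $\partial_cF=0$ define the image of $\nu$.

**Theorem 5.1.** *Let $k$ be any field, $B$ a box at $\xi$, $\ell$ a probe, and $F$ a melded Morse system on $\rho^{-1}(B)$. The following are equivalent.*

1. *$F$ extends to a microlocal perverse sheaf with support in $\Lambda$ near $\xi$.*
2. *$F$ has such an extension to all of $\rho^{-1}(B)$.*
3. *$\mathcal L$ has a section over $B-Y$.*
4. *$\mathcal L|_\ell$ has a section.*
5. *$\partial_cF=0$ for every chord $c$ of $\ell$.*

*In particular, condition* (5) *does not depend on any of the choices made.*

We begin with two auxiliary statements.

**Lemma 5.2.** *Suppose $\ell$ satisfies* (a), *and let $\ell'\subset\ell$ be a disk containing $\ell\cap\Delta$ in its interior. Every section of $\mathcal L|_{\ell'}$ extends to $B-Y$.*

*Proof.* By Proposition 3.3, $\mathcal L$ is locally constant on $B-\Delta$. By Lemma 1.3, the given section determines a section $\sigma$ on $B-\Delta$.

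Consider the set of points of $\Delta-Y$ across which $\sigma$ extends. It is open and contains $\ell\cap\Delta$. To see that it is closed, let $x$ be a limit point, and let $V$ be as in Proposition 3.3(2). Choose a nearby point $x'$ of the set. Since $\#H_{x'}=\#H_x$, the germ of $\sigma$ at $x'$ comes from a section over $V$. That section equals $\sigma$ on the connected set $V-\Delta$, so $\sigma$ extends across $x$.

Every component of $\Delta-Y$ meets $\ell$. Hence $\sigma$ extends across every point of $\Delta-Y$. The local extensions are unique by Proposition 3.3(2), so they glue. ∎

**Proposition 5.3.** *The sheaf $\mathcal L|_\ell$ has a section if and only if all the defects vanish.*

*Proof.* Let $W_r=\{w\in W:0<|f(w)|<r\}$. A *solution of radius $r$* is an assignment $w\mapsto m_w\in\operatorname{Hom}(w)$ on $W_r$ with the following property: for every $w\in W$ of length less than $r$, including length zero, the formula of Proposition 3.4 holds for all $w'$ close enough to $w$. By Propositions 3.3 and 3.4, the sections of $\mathcal L|_\ell$ are exactly the solutions of infinite radius.

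A solution obeys the rules of Steps 1 and 2. So it agrees with the values of §4 on pairs of nonexceptional direction. The points of $\ell$ over which all directions are nonexceptional are dense. By Proposition 3.4(2) and induction on length, there is therefore at most one solution of each radius.

If there is a section, its transports over $x$ solve both systems of Step 3, and the defects vanish.

Conversely, assume the defects vanish. For small $r$, the set $W_r$ lies over small disjoint neighborhoods of the points of $\ell\cap\Delta$. Arbitrary lifts near these points give a solution of radius $r$. By uniqueness there is a solution $m$ of largest radius $r\in(0,\infty]$. Suppose that $r$ is finite.

*Claim. Near each $x\in\ell$ there is a lift $G$ with $m(G)=m$ on $W_r$. Its coordinates at $x$ of length at most $r$ are uniquely determined.*

The coordinates of length less than $r$ must be the given $m_w$. With this choice $m(G)=m$ near these pairs, and near the pairs of length zero. The coordinates of length greater than $r$ play no role.

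Let $w=(p,q)$ have length exactly $r$, and let $W(w)$ be the set of nearby pairs specializing to $w$. We must show that exactly one value $\eta$ of $m_w(G)$ gives $m(G)=m$ on $W(w)\cap W_r$. By Proposition 3.4(2), these problems for different $w$ are independent.

*Case 1: $x\notin\Delta$.* Work over a small disk around $x$, namely $V_c$ if $w$ is a chord $c$. Consider the sheets through the proper subsegments of $w$. By (3.3) and induction on length, $m-m(G)$ is locally constant on each of them, and hence zero. By (3.3) again, $m-m(G)$ is locally constant on $W(w)\cap W_r$. So each component of this set determines exactly one $\eta$.

If $w$ is not a chord, there is a single component; on $\partial\ell$ this follows from (d). If $w=c$ is a chord, there are two components. They determine $\eta=m_c^+$ and $\eta=m_c^-$, which agree by hypothesis.

*Case 2: $x\in\Delta$.* On every branch of $W(w)$, the derivative of $f$ is close to $y_1(q)-y_1(p)$. This number is nonzero by (b). So there is a direction in $\ell$, which we call rightward, along which length increases at a rate bounded below on all these branches.

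Choose a small thin rectangle centered at $x$, such that over its left side all of $W(w)$ lies in $W_r$. Take it so small that over it $m(G)=m$ on all pairs specializing to pairs of length less than $r$.

By Proposition 3.4(2), exactly one $\eta$ gives $m(G)=m$ on $W(w)$ over the midpoint of the left side. Any point of the rectangle can be reached from there by moving along the left side and then rightward. Along such a path no branch of $W(w)$ enters $W_r$. We show that the equality $m(G)=m$ on $W(w)\cap W_r$ persists along the path. There is nothing to prove at $x$ or beyond it, since this set is empty there.

Consider formula (3.3) at a point of $W(w)\cap W_r$. Each pair occurring in it is of one of three kinds:

- it lies in $W(w)\cap W_r$;
- it specializes to a pair of length less than $r$;
- it specializes to $(p_1,q_1)\ne(p,q)$, with $t(p_1)=t(p)$ and $t(q_1)=t(q)$.

A chain containing a pair of the third kind also contains a step between two different pieces of $\Lambda$ over the same point of the front. Its term vanishes by Proposition 3.4(1). On pairs of the second kind we already know that $m=m(G)$.

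Hence, if the equality holds over some point of the path, (3.3) gives it slightly further on, because no new branches enter $W_r$. If it holds just before some point, then (3.3) and induction on length give it at that point. So it holds along the whole path. This proves the claim.

Now choose finitely many compact sets whose interiors cover $\ell$, each with a lift as in the claim on a neighborhood of it. On an overlap, two of these lifts have the same coordinates of length at most $r$. By Proposition 3.4 and compactness, they have the same coordinates of length less than some $r'>r$. Together they define a solution of radius $r'$. This contradicts the choice of $r$. ∎

*Proof of Theorem 5.1.* The implications (2)⇒(1) and (3)⇒(4) are trivial. Lemma 5.2 gives (4)⇒(3), and Proposition 5.3 gives (4)⇔(5).

(1)⇒(3). The local model of the extension at $\xi$ is a lift of $F$ over $V-\rho(Z)$, for some neighborhood $V$ of $0$. For general small $s'$, the disk $D\times\{s'\}$ satisfies (a), and its intersection with $\Delta$ lies in a subdisk contained in $V$. Apply Lemma 5.2.

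(3)⇒(2). Let $G$ be a lift over $B-Y$, and let $j$ be the inclusion of $(B-Y)\times\mathbb C$ in $B\times\mathbb C$. Choose a complex $\mu$-stratification of $B\times\mathbb C$ compatible with $H$ and $Y\times\mathbb C$. The characteristic variety of $G$ lies in the union of the conormal bundles of the strata. So $G$ is constructible for this stratification [KS, §§8.4–8.5], and so is $j_!G$. Put
$$P={}^pH^0(j_!G[d+1]).$$

The support of $\mu P$ lies in $\Lambda\cup\Lambda'$, where $\Lambda'$ is a Legendrian variety lying over $Y$. The intersection $\Lambda\cap\Lambda'$ is contained in $\rho^{-1}(Y)$, which has dimension at most $d-2$.

Off this intersection, $\mu P$ has an idempotent equal to $1$ on $\Lambda$ and to $0$ on $\Lambda'$. By (E2) the idempotent extends. Its image is supported on $\Lambda$ and is isomorphic to $F$ off $\rho^{-1}(Y)$. By (E2) again, it is isomorphic to $F$ off $Z$. ∎

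Local extensions glue by (E2). So over any field, the image of $\nu$ is cut out by the relations in any collection of boxes covering $Z$. Over $\mathbb C$ far fewer boxes are needed.

**Theorem 5.4.** *Let $k=\mathbb C$ and let $U\subset\Lambda$ be open. On each irreducible component of $Z\cap U$ of codimension two in $\Lambda$, choose any point, and choose a box in $U$ and a probe at that point. Then $\nu$ is an equivalence from $\mathrm E_\Lambda(U)$ to the full subcategory of $\mathrm M_\Lambda(U)$ on which $\partial_c$ vanishes for all chords of these probes.*

*Proof.* Full faithfulness is (E2), and the relations are necessary by Theorem 5.1.

Suppose $F$ satisfies the relations. Let $Z^\circ$ be the set of smooth points of $Z\cap U$ of dimension $d-2$. Let $O\subset Z^\circ$ be the open set of points near which $F$ extends. By Theorem 5.1, $O$ meets every component of $Z^\circ$. It is enough to show that $O$ is closed in $Z^\circ$, for then $O=Z^\circ$ and (E4) finishes the proof.

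Work in a box at a limit point of $O$, in which $Z$ is a connected manifold. There is a nowhere dense analytic subset $Z'\subset Z$ such that near every $\xi_1\in Z-Z'$:

- $\rho$ embeds $Z$;
- $\rho^{-1}\rho(Z)=Z$;
- $\Delta$ has constant multiplicity along the image of $Z$.

Take a small box at $\xi_1$, with the same $\rho$ and $\Delta$ and a general $x_1$-direction. Let $\xi_2\in Z$ be close to $\xi_1$. Then $\xi_2$ is the only point of this box over $\rho(\xi_2)$. By constancy of the multiplicity, the $x_1$-line through $\rho(\xi_2)$ meets $\Delta$ nowhere else.

The proof of (1)⇒(3) therefore works with $\xi_2$ in place of the center of the box. Hence $\xi_2\in O$ implies $\xi_1\in O$. So $O$ contains the connected set $Z-Z'$, and by (E4) it contains $Z'$ as well. ∎

## 6. Examples

In this section $d=2$ and $Z$ is the origin. The varieties are weighted homogeneous, so we may take the probe $s=1$.

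**Example 6.1. A quadratic relation.** Let the front have the three sheets
$$t_1=-(s+x_1)^2,\qquad t_2=0,\qquad t_3=(s-x_1)^2 .$$
The second component of $\Lambda$ meets each of the others along a line. The chords are $(1,3)$ and $(3,1)$, over $x_1=0$.

The arcs of type $(1,3)$ through $x_\pm$ begin at $x_1=\pm i$, where the two sheets cross transversally. They satisfy $|1+x_1^2|<1$ and so avoid the real axis, which is the only place where $t_2$ lies between $t_1$ and $t_3$. Thus $m_{(1,3)}=0$ at both $x_+$ and $x_-$.

The maps $m_{(1,2)}$ and $m_{(2,3)}$ are carried from $x_1=-1$ and $x_1=1$ along straight lines, without events. The point $t_2$ is to the left of the segment at one of $x_\pm$, and to the right at the other. So the relations are
$$m_{(2,3)}\,h\,m_{(1,2)}=0,\qquad m_{(2,1)}\,h\,m_{(3,2)}=0 .$$

**Example 6.2. The relations may have no nonzero solution.** The front $t^2=x_1^3(s-x_1)^2$ gives the open Whitney umbrella. Here $\Lambda-Z\cong\mathbb C^2-\{0\}$ is smooth, and it carries an object of rank one (see §7).

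There are two chords, over $x_1=3/5$. From each, one arc descends to the crossing at $x_1=1$ and the other to the cusp at $x_1=0$. The relations therefore say that both transports in the local model $G_p$ at the cusp vanish.

If they do vanish, the kernels of the two maps $u$ are invariant under both monodromies in a fibre. They then give a decomposition of $\Phi_p$ that does not depend on $x_1$. But a loop around $x_1=0$ exchanges the two summands. Hence $\Phi_p=0$, and no nonzero melded Morse system extends.

**Proposition 6.3.** *Suppose $\operatorname{char}k\neq2$. For every $\delta\ge1$ there is a Legendrian surface, with a probe having $2\delta$ chords, such that none of the relations follows from the others.*

*Proof.* Let $g=\prod_{i=0}^{\delta}(x_1-is)$, and take the front with sheets $t=0$ and $t=g^2$. There are two chords between each two consecutive roots of $g(x_1,1)$. With only two sheets there are no events. So the relations say that the initial maps at consecutive roots agree under parallel translation, in each of the two directions between the sheets.

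Let $\mathcal K$ be the rank one local system with monodromy $-1$ around $\{t=g^2\}$, extended by zero. It is trivial on $\{t=0,\ g\ne0\}$, so there is a nonzero map $\mathcal K\to k_{\{t=0\}}$. Multiplying this map by $\epsilon\in k$ defines an extension of perverse sheaves
$$0\to k_{\{t=0\}}[2]\to P_\epsilon\to\mathcal K[3]\to0 .$$
The transport from the sheet $t=0$ is zero, because the monodromy around that sheet is trivial. On the other sheet $v=1-T=2$, so the transport from it is $2\epsilon$ times a fixed parallel isomorphism.

Off $\{g=0\}$, the object $\mu P_\epsilon$ is canonically independent of $\epsilon$. We may therefore glue a system $F$ that equals $\mu P_{\epsilon_i}$ along the $i$-th punctured line, for arbitrary $\epsilon_0,\dots,\epsilon_\delta$. Its defects vanish in one direction. In the other they are $\epsilon_i-\epsilon_{i-1}$, up to invertible factors.

The choices $(0,\dots,0,1,\dots,1)$ violate exactly one relation each. The symmetry $t\mapsto g^2-t$ handles the remaining $\delta$ relations. ∎

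## 7. Normal Legendrian varieties

In this section we show that a normal singularity of codimension two always imposes a relation. We assume that $Z$ contains the singular locus of $\Lambda$, as $\Lambda^2$ does when $\Lambda$ is normal.

We recall the structure of $\mathrm E$ along a smooth Legendrian variety in a box. Locally it has a generating function $\phi(x,z)$, with $z\in\mathbb C^d$. The integral vanishing cohomology of the functions $\phi(x,\cdot)$ is a local model whose Morse groups are infinite cyclic. Two such models are locally isomorphic after microlocalization, uniquely up to sign. They can be glued when the variety is spin [CKNS, Corollary 1.2].

In that case we get, for every field $k$, an object $F_k$ of rank one with $\mu hom(F_k,F_k)=k$. Its parallel translations and initial maps are integers that do not depend on $k$. Tensoring with a local system $L$ of $k$-vector spaces gives an object $F_k\otimes L$.

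**Theorem 7.1.** *Let $\Lambda$ be normal and $k=\mathbb C$. Then $\nu:\mathrm E_\Lambda\to\mathrm M_\Lambda$ is an equivalence of stacks if and only if the singular locus of $\Lambda$ has codimension at least three.*

*Proof.* At a smooth point we can arrange that $\rho$ is an isomorphism. Then there are no chords, and every system extends. Together with (E4), this proves that the condition is sufficient.

Conversely, let $\xi$ be a general point of a codimension two component of the singular locus. A general transverse slice at $\xi$ is a singular normal surface germ. Let $N$ be its link. Near $\xi$, and near each neighboring point of $Z$, the space $\Lambda-Z$ is homotopy equivalent to $N$. It is spin, because $N$ is an orientable three-manifold with trivial normal bundle. So the objects $F_k$ exist.

**Step 1.** *There are a finite quotient $Q$ of $\pi_1(N)$, a finite prime field $\mathbb F$, and a class in $H^3(Q,\mathbb F)$ whose image $\varepsilon\in H^3(N,\mathbb F)$ is nonzero.*

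By Mumford's theorem [M], $\pi_1(N)\neq1$. If this group is finite, take it as $Q$. The universal cover of $N$ is then a homotopy sphere, so $H_3(N)\to H_3(Q)=\mathbb Z/|Q|$ is onto. Any prime dividing $|Q|$ will do.

Suppose the group is infinite. The link $N$ is an irreducible graph manifold [N], so it is aspherical. The fundamental group of such a manifold is good in the sense of Serre [WZ]. This implies that every class in $H^3(N,\mathbb F)$ comes from a finite quotient.

**Step 2.** *If $F_{\mathbb C}\otimes\mathbb C[Q]$ extends across $\xi$, then so does $F_{\mathbb F}\otimes L$ for every finite-dimensional $\mathbb F[Q]$-module $L$.*

By Remark 4.2, after choosing base paths, the defect $\partial_c(F_k\otimes L)$ is the action on $L$ of an element of $\mathbb Z[Q]$. This element depends on neither $k$ nor $L$. By Theorem 5.1 over $\mathbb C$, it acts as zero on $\mathbb C[Q]$, so it is zero. Now apply Theorem 5.1 over $\mathbb F$.

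**Step 3.** *The objects $F_{\mathbb F}\otimes L$ cannot all extend.*

Suppose they do. Let $P(L)$ be the germ of a perverse sheaf given by the local model of the extension at $\xi$. By (E2) and Lemma 2.1, $P$ is a functor of $L$.

This functor is exact. Indeed, apply it to an exact sequence. The homology of the resulting complex has zero Morse groups, so it is a local system. It has rank zero by (3.1).

Represent the class of Step 1 by an exact sequence of finite-dimensional $\mathbb F[Q]$-modules
$$0\to\mathbb F\to L_1\to L_2\to L_3\to\mathbb F\to0 .$$
Applying $P$ gives a morphism $P(\mathbb F)\to P(\mathbb F)[3]$ in the derived category.

Embed $\Lambda$ in the cotangent bundle by the section $dt-y\,dx$. Our morphism defines a degree three cohomology class of $\mu hom(P(\mathbb F),P(\mathbb F))$ on a neighborhood of $\xi$ in $\Lambda$. On $\Lambda-Z$ we have $\mu hom(P(\mathbb F),P(L))=L$, functorially in $L$. So the class restricts there to $\pm\varepsilon$.

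By the perversity in (E1), the sheaf $H^3\mu hom(P(\mathbb F),P(\mathbb F))$ is supported in codimension at least three in $\Lambda$. Hence our class vanishes on a neighborhood of a general point of $Z$. Removing $Z$ from this neighborhood gives $\varepsilon=0$, a contradiction.

Steps 2 and 3 show that the melded Morse system $F_{\mathbb C}\otimes\mathbb C[Q]$ is not in the image of $\nu$. ∎
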